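\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newcommand{\abs}[1]{\left| #1 \right|}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Covering times for Richardson's model on Cayley graphs of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Cayley graph is called normal if its generating set is closed under conjugation, as is always the case for an abelian group. Assign independent mean $1$ exponential costs to the edges of a normal Cayley graph with $N$ vertices and degree $d$. We prove that, as $d\to\infty$, the time Richardson's model needs to infect the whole graph is asymptotic to $\frac1d\ln\sum_x e^{\tau(x)}$, where $\tau(x)$ is the time $t$ at which the heat kernel from the origin to $x$ equals $e^{-t}$. Adding $\frac1d\ln N$ gives the asymptotics of the weighted diameter. Nothing is assumed about the size of the graph, its mixing properties or any product structure. Janson's constants $2$ and $3$ for the complete graph and the covering problem of Fill and Pemantle for the hypercube are two instances of the formula. The main step is a large deviation estimate, with the optimal rate, for the number of healthy vertices at a given time.
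\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a group of finite order $N$ with identity $o$, and let $S\subseteq\Gamma\setminus\{o\}$ be a symmetric generating set of size $d$. The Cayley graph $G$ has vertex set $\Gamma$ and an edge between $x$ and $xg$ for all $x\in\Gamma$ and $g\in S$. We call $G$ \emph{normal} if $xSx^{-1}=S$ for all $x\in\Gamma$. Examples are complete graphs, hypercubes, Hamming graphs, tori of any dimension and range, Paley graphs and all other Cayley graphs of abelian groups, as well as the symmetric group generated by transpositions.

Give the edges of $G$ independent exponential passage times with mean $1$, and let $T(x,y)$ be the least total passage time of a path from $x$ to $y$. If we declare $x$ infected from time $T(o,x)$ onwards, we obtain the Markov process known as Richardson's model. We study the \emph{covering time} and the \emph{diameter},
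\[
C_G=\max_x T(o,x)\qquad\text{and}\qquad D_G=\max_{x,y}T(x,y).
\]

For the complete graph, Janson \cite{j99} showed that a typical first-passage time, the covering time and the diameter are asymptotically $1$, $2$ and $3$ times $(\ln N)/N$. There are results of the same kind for sparse random graphs \cite{dklp10,al15} and for long-range models on the torus \cite{hl24}. In these settings the geometry is invisible to first order, in that almost all pairs of vertices are equally far apart and the slowest vertices are found among the typical ones.

Much less is known when geometry matters. For the hypercube, Fill and Pemantle \cite{fp93} bounded the covering time from below by $1.414\ldots-o(1)$. Bollob\'as and Kohayakawa \cite{bk97} bounded the covering time and the diameter from above in terms of the first-passage time between antipodal vertices. Martinsson \cite{m16} proved that this time converges to $\ln(1+\sqrt2)$, which gave the upper bound $1.574\ldots+o(1)$ on the covering time. His proof compares Richardson's model with Durrett's \emph{branching translation process} (BTP), in which a vertex may be infected any number of times. He later showed \cite{m18} that the BTP also predicts diagonal first-passage times in high Cartesian powers of a fixed normal Cayley graph. Dey and Kim have recently treated point-to-point times on spread-out cycles \cite{dk26a} and on rapidly mixing graphs \cite{dk26b}. These last results concern one pair of vertices at a time. The covering time is governed by events of probability as small as $1/N$, and it is not predicted by the covering time of the BTP, as Zhang \cite{z26} points out for the hypercube.

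We show that the covering time and the diameter can nevertheless be computed from the first moment of the BTP, on every normal Cayley graph of large degree. Let $p_t(x,y)$ be the transition probabilities of the simple random walk on $G$ with jump rate $1$. For $x\neq o$ the function $e^tp_t(o,x)$ increases from $0$ to $\infty$. We let $\tau(x)$ be the time at which it equals $1$, and put
\begin{equation}
\Lambda=\Lambda(G)=\ln\sum_{x\neq o}e^{\tau(x)}.
\end{equation}
Our main result is the following.

\begin{theorem}\label{thm:main}
For any sequence of finite normal Cayley graphs with $d\to\infty$, we have
\[
\frac{d\,C_G}{\Lambda}\to1\qquad\text{and}\qquad\frac{d\,D_G}{\Lambda+\ln N}\to1
\]
in probability and in $L^p$ for every $1\leq p<\infty$.
\end{theorem}

At most $e^t$ vertices satisfy $e^tp_t(o,x)\geq1$, so that
\begin{equation}\label{eq:Lambdalower}
\Lambda\geq2\ln(N/2).
\end{equation}
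Thus Janson's constants are the smallest possible, and $D_G/C_G$ is asymptotically at most $3/2$. By Theorem \ref{thm:main}, these constants are attained precisely when $\Lambda\sim2\ln N$. Here are two sufficient conditions.

\begin{corollary}\label{cor:23}
In the setting of Theorem \ref{thm:main}, suppose that the random walk has spectral gap at least $1-o(1)$, or that its total variation mixing time is at most $(\frac12+o(1))\ln N$. Then $C_G\sim2(\ln N)/d$ and $D_G\sim3(\ln N)/d$ in probability.
\end{corollary}

For instance, random transpositions on $n$ symbols mix in time $(\frac12+o(1))n\ln n$ \cite{ds81}. Hence the transposition graph has $C_G\sim4(\ln n)/n$ and $D_G\sim6(\ln n)/n$.

Other graphs give other constants. On the $n$-cube we have $e^tp_t(o,x)=\sinh(t/n)^{\abs x}\cosh(t/n)^{n-\abs x}$. If $\vartheta(\alpha)$ solves $(\sinh\vartheta)^\alpha(\cosh\vartheta)^{1-\alpha}=1$, then Theorem \ref{thm:main} gives the limiting covering time
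\[
\max_{0\leq\alpha\leq1}\bigl(\vartheta(\alpha)-\alpha\ln\alpha-(1-\alpha)\ln(1-\alpha)\bigr)\approx1.435,
\]
and the limiting diameter is larger by $\ln2$. On the Cartesian product of complete graphs of orders $n$ and $\lfloor n^\alpha\rfloor$, where $0<\alpha<1$, both the typical and the largest value of $\tau$ are asymptotic to $2\ln n$. So there $C_G\sim(3+\alpha)(\ln n)/n$ and $D_G\sim(4+2\alpha)(\ln n)/n$.

The formula has a simple interpretation. The infection is due at $x$ at time $\tau(x)/d$, and the $d$ edges at $x$ hold it off for a further time $s/d$ with probability $e^{-s}$. This suggests that the number of healthy vertices at time $t/d$ is roughly
\[
U(t)=\sum_{x\neq o}e^{-(t-\tau(x))^+}.
\]
We deduce Theorem \ref{thm:main} from the fact that this is correct at the exponential scale.

\begin{theorem}\label{thm:healthy}
For every $0<\eps<1$ there is a $d_0$ such that, for every finite normal Cayley graph of degree $d\geq d_0$ and every $t\geq\ln d$,
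\begin{align}
\E\abs{\{x:d\,T(o,x)>(1-\eps)t\}}&\geq\eps\,U(t),\label{eq:healthylower}\\
\E\abs{\{x:d\,T(o,x)>(1+\eps)t\}}&\leq e^{\eps t}\,U(t).\label{eq:healthyupper}
\end{align}
\end{theorem}

The difficulty is the upper bound, since delays need not occur at the endpoints of a path. In the product of two complete graphs above, two of the large cliques are joined by about $d$ edges, and blocking these is no less likely than isolating a vertex. We must show that, on average over $x$, no cheaper obstruction exists anywhere along the way. For Cayley graphs that are not normal, Theorem \ref{thm:main} can fail by an unbounded factor, see Remark \ref{rem:counter}.

Section \ref{sec:setup} fixes notation and outlines the proof in three propositions, which are proved in Sections \ref{sec:short} and \ref{sec:move}. Theorem \ref{thm:healthy} is derived in Section \ref{sec:healthy}, and Theorem \ref{thm:main} and its corollary in Section \ref{sec:main}.

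\section{Richardson's model, the BTP, and predicted times}\label{sec:setup}

From now on, all passage times are multiplied by $d$. We use the graphical construction of Richardson's model. Each ordered pair of adjacent vertices carries an independent Poisson process of \emph{arrows} of rate $1/d$. A \emph{trajectory} of duration $s$ is a walk $\gamma_0,\dots,\gamma_J$, $J\geq0$, together with jump times $0<t_1<\dots<t_J<s$. It is \emph{open} if, for each $i$, there is an arrow from $\gamma_{i-1}$ to $\gamma_i$ at time $t_i$. Let $R_s(B)$ be the set of endpoints of open trajectories of duration $s$ that start in $B$. Then $R_s(B)$ is Richardson's model started from $B$. In particular, the process $R_s(\{o\})$ has the same law as $\{x:T(o,x)\leq s\}$. Reversing time and all arrows gives
\begin{equation}\label{eq:dual}
\Pp(R_s(B)\cap Z=\emptyset)=\Pp(R_s(Z)\cap B=\emptyset).
\end{equation}

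The \emph{weight} of a set of trajectories is its measure with respect to $d^{-J}dt_1\cdots dt_J$, summed over walks. Let $\omega$ be the set of arrows, and let $\omega+\gamma$ be obtained by adding the arrows used by $\gamma$. The multivariate Mecke formula says that, for $f\geq0$,
\begin{equation}\label{eq:mecke}
\E\sum_{\gamma\text{ open}}f(\gamma,\omega)=\int\E f(\gamma,\omega+\gamma)\,d\gamma,
\end{equation}
where $d\gamma$ denotes weight. We also use Harris' inequality, by which bounded decreasing functions of $\omega$ are non-negatively correlated. See \cite{lp17} for both.

Let $P$ be the transition matrix of the discrete-time simple random walk. The trajectories of duration $s$ from $y$ to $z$ have total weight
\[
m_s(y,z)=\sum_{j\geq0}\frac{s^j}{j!}P^j(y,z)=e^sp_s(y,z).
\]
This is also the mean number of particles at $z$ in a BTP started from $y$. The kernels $m_s$ are symmetric, increase with $s$, form a semigroup, and satisfy
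\begin{equation}\label{eq:mbasic}
\sum_zm_s(y,z)=e^s,\qquad m_s(y,z)\leq\ind_{y=z}+e^s/d.
\end{equation}
When a set is written as an argument of a function on vertices, we sum over its elements. Thus $\Pp(z\in R_s(B))\leq m_s(B,z)$.

Normality has two consequences that we need. First, right multiplication by any group element is an automorphism of $G$, and so $m_s(o,\cdot)$ is invariant under conjugation. Second, the bijection
\begin{equation}\label{eq:swap}
(g,h)\mapsto(ghg^{-1},g)
\end{equation}
of $\Gamma^2$, which preserves the product of the two entries, maps $S^2$ onto itself.

For a non-empty set $B$ and $x\notin B$, the \emph{predicted time} $\Theta(B,x)$ is the solution $s$ of $m_s(B,x)=1$. For $x\in B$ we put $\Theta(B,x)=-\infty$. Note that $\tau(x)=\Theta(\{o\},x)$.

\subsection{Outline of proof of Theorem \ref{thm:main}}

Fix $0<\eps<1/10$, and then $\delta>0$ sufficiently small in terms of $\eps$. Put
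\[
\theta=1-2\eps,\qquad\ell=\ln d,\qquad k=\delta\ell/4,\qquad L=\lceil\sqrt\delta\,\ell\rceil.
\]
We assume throughout that $d$ is large. All asymptotic statements are as $d\to\infty$, uniformly in the graph and in the sets, functions and times involved. The letters $c$ and $C$ denote positive constants. We write $a\gtrsim b$ if $a\geq\ell^{-C}b$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has probability $O(d^{-C})$ for every $C$.

We aim to show that predicted times decrease at unit speed as the infection grows. This amounts to showing that $m_{s-v}(R_v(B),x)$ does not fall much as $v$ increases. It can fall because the infected set saturates part of the graph, or because too few infected vertices contribute to it. Neither happens for a while if $B$ has moderate size.

\begin{proposition}\label{prop:small}
Let $B,Z\subseteq\Gamma$ satisfy $\abs B\leq d^{1/4}$ and $\sum_{y\in B}\min(1,m_s(y,Z))\geq d^\delta$, and let $0\leq v\leq\min(s,\ell/10)$. Then w.o.p.\ $m_{s-v}(R_v(B),Z)\geq1$.
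\end{proposition}

For an arbitrary set $B$ there is one possible obstruction. Define
\[
K_s(x)=\{z:m_s(z,x)\geq d^{-\delta}\}.
\]
We say that $B$ is \emph{close} to a set $K$ if $B$ meets $K$, or if at least $d^{1-\delta}$ vertices of $B$ have a neighbor in $K$.

\begin{proposition}\label{prop:general}
For every $a>0$ there is an $a'$ with the following property. If $s\geq2k$ and $m_s(B,x)\geq\ell^{-a}$, then w.o.p.\ either $m_{s-k}(R_k(B),x)\geq\ell^{-a'}$, or $R_k(B)$ is close to $K_s(x)$.
\end{proposition}

In the second case, progress may depend on a single arrow. We need the waiting time for such an arrow to have rate almost $1$, so almost $d$ edges must be useful. This need not be so for an individual target $x$, and we therefore perturb the target. Let $\xi$ be a product of $L$ independent uniform elements of $S$, independent of the arrows. We write $\Pp_\xi$ and $\E_\xi$ for averages over $\xi$ alone. Since $L^L/L!\geq2^{L-1}$,
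\begin{equation}\label{eq:pad}
m_{s+L}(B,x)\geq2^{L-1}\,\E_\xi\,m_s(B,x\xi).
\end{equation}

We say that an increasing property of vertex sets is \emph{reached from $B$ in time $a$} if
\begin{equation}\label{eq:reached}
\Pp\bigl(R_{a+r}(B)\text{ lacks the property}\bigr)\leq d^{o(1)}e^{-\theta r}\qquad\text{for all }0\leq r\leq\ell.
\end{equation}
This is true, in particular, if $R_a(B)$ has the property w.o.p. Such statements can be composed a bounded number of times. Indeed, if one property is reached in time $a$, and a second is reached in time $b$ from every set having the first, then the second is reached in time $a+b$. To see this, use the strong Markov property and sum over the $O(\ell)$ possible integer parts of the first delay.

\begin{proposition}\label{prop:move}
Suppose that $t\geq0$ and $\Pp_\xi(m_t(B,x\xi)\geq1)\geq\frac12$, and let $0\leq v\leq\ell/20$. Then the property $\Theta(\,\cdot\,,x)\leq t-v+2L$ is reached from $B$ in time $v+5L$.
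\end{proposition}

The hypothesis concerns $x\xi$ and the conclusion concerns $x$, so this cannot be iterated for one fixed target. However, the map $x\mapsto x\xi$ permutes $\Gamma$. The perturbation therefore costs nothing once we sum over $x$, and iteration gives Theorem \ref{thm:healthy}. The upper bounds in Theorem \ref{thm:main} follow by a union bound. The lower bounds come from isolated vertices, as in \cite{fp93} and \cite{j99}.

\section{Proof of Propositions \ref{prop:small} and \ref{prop:general}}\label{sec:short}

The \emph{bridge} of duration $s>0$ from $B$ to $Z$ is a random trajectory from $B$ to $Z$, chosen with probability proportional to weight. Let $X_u$ be its position at time $u$, and write $M=m_s(B,Z)$ and $h_u(z)=m_{s-u}(z,Z)$. The bridge is a Markov process with
\begin{equation}\label{eq:bridge}
\Pp(X_u=z)=\frac{m_u(B,z)h_u(z)}{M},\qquad\Pp(X_v=z\mid X_u=y)=\frac{m_{v-u}(y,z)h_v(z)}{h_u(y)}.
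\end{equation}
Its reversal is the bridge from $Z$ to $B$. Given $X_u=y$, the parts before and after time $u$ are bridges from $B$ to $y$ and from $y$ to $Z$. For any stopping time $\sigma$ and any $u<s$ we have
\begin{equation}\label{eq:hold}
M\,\E\left[\frac{\ind_{\sigma\leq u,\,X_\sigma=z}}{h_\sigma(z)}\right]\leq m_u(B,z),
\end{equation}
because on the indicated event the conditional probability that $X_u=z$ is at least $h_u(z)/h_\sigma(z)$.

The first lemma is a form of Han's inequality \cite{h78}, and may be viewed as an entropic relative of Pl\"unnecke's inequality \cite{p70}. The argument is the one used in \cite{kv83} for the entropy increments of a random walk.

\begin{lemma}\label{lemma:entropy}
For $0\leq u\leq s$ we have $\E\ln m_u(B,X_u)\leq\frac us\ln M$ and $\E\ln h_u(X_u)\leq(1-\frac us)\ln M$.
\end{lemma}

\begin{proof}
By reversal it suffices to prove the first inequality. By conditioning on $X_s$, we may assume that $Z$ is a single vertex. Fix $j\geq1$, put $u_i=is/j$ and $Y_i=X_{u_{i-1}}^{-1}X_{u_i}$, and let $\kappa=m_{s/j}(o,\cdot)$. The law of $(Y_1,\dots,Y_j)$ is proportional to $\prod_i\kappa(Y_i)$ times a function of $Y_1\cdots Y_j$. It is therefore preserved when \eqref{eq:swap} is applied to $(Y_i,Y_{i+1})$. Hence $\E\ln\kappa(Y_i)$ does not depend on $i$ and, with $\mathsf H$ denoting entropy,
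\[
\mathsf H(Y_i\mid Y_{i+1},\dots,Y_j)\leq\mathsf H(Y_i\mid Y_{i+2},\dots,Y_j)=\mathsf H(Y_{i+1}\mid Y_{i+2},\dots,Y_j).
\]
Let $b_i=\E\ln m_{u_i}(B,X_{u_i})$. The transition probabilities of the reversed bridge give
\[
b_i-b_{i-1}=\mathsf H(Y_i\mid Y_{i+1},\dots,Y_j)+\E\ln\kappa(Y_i).
\]
So $(b_i)$ is convex. As $b_0=0$ and $b_j=\ln M$, the inequality holds for rational $u/s$. The general case follows by continuity.
\end{proof}

We turn this into a barrier estimate, by an optional stopping argument familiar from branching random walks \cite{s15}. We will use repeatedly that, by the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:CS}
\E Y\geq1\quad\text{implies}\quad\Pp(Y>0)\geq\|Y^+\|_2^{-2}.
\end{equation}

\begin{lemma}\label{lemma:ballot}
Suppose that $B$ is a single vertex, and let $H_u=\ln h_u(X_u)$.
\begin{enumerate}
\item[i)] If $v\leq\min(s,\ell)$, then $\Pp(H_u\leq1+H_0^+\text{ for all }u\leq v)\geq c\ell^{-4}$.
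\item[ii)] If $v\leq\min(s/2,\ell)$ and $-\ell\leq H_0\leq0$, then $\Pp(H_v\leq1+H_0/2)\geq c\ell^{-2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:bridge} and \eqref{eq:mbasic} we have $\E e^{H_0-H_v}\leq e^v$, so $\|(H_0-H_v)^+\|_2\leq v+2$. Part ii) follows from this, Lemma \ref{lemma:entropy} and \eqref{eq:CS} with $Y=1+H_0/2-H_v$.

For i), note that $H_u\leq s-u\leq1$ when $u\geq s-1$. We may thus assume that $v\leq s-1$, so that $s/(s-v)\leq1+v$. By Lemma \ref{lemma:entropy} and the Markov property,
\[
V_u=1+H_0^+-\frac{s}{s-u}H_u
\]
is a submartingale on $[0,v]$. It satisfies $V_0\geq1$ and $V_v^+\leq\frac{s}{s-v}\bigl(V_0+(H_0-H_v)^+\bigr)$, whence $\|V_v^+\|_2\leq C\ell^2V_0$. Let $\sigma$ be the first time at which $V_u\leq0$. Applying \eqref{eq:CS} to $V_{\min(\sigma,v)}/V_0$ gives $\Pp(\sigma>v)\geq c\ell^{-4}$. On this event, $H_u\leq1+H_0^+$ for all $u\leq v$.
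\end{proof}

The next lemma says that, over short times, the infected set has density $\min(1,m_v(B,\cdot))$ up to logarithmic factors. Planting a trajectory and counting its competitors follows Martinsson's treatment of uncontested particles \cite{m16}. The use of Harris' inequality follows the proof of Janson's lower tail bound \cite{j90}.

\begin{lemma}\label{lemma:density}
Let $0<v\leq k$, and let $\varphi:\Gamma\to[0,1]$ vanish at graph distance more than $\ell^2$ from $B$. Suppose that
\[
\mu:=\sum_z\varphi(z)\min(1,m_v(B,z))\geq d^{\delta/3}.
\]
Then w.o.p.\ $\varphi(R_v(B))\geq\ell^{-9}\mu$.
\end{lemma}

\begin{proof}
Fix $z\notin B$ with $\varphi(z)>0$. Put $v_z=\min(v,\Theta(B,z))$ and $\mu_z=m_{v_z}(B,z)=\min(1,m_v(B,z))$. Let $\mathcal G$ be the set of trajectories of duration $v_z$ from $B$ to $z$ that have at most $\ell^4$ jumps, are self-avoiding, and whose position $y$ at each time $u$ satisfies $m_u(B,y)\leq e$.

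By Lemma \ref{lemma:ballot} i) for the reversed bridge, the trajectories satisfying the last condition have weight at least $c\ell^{-4}\mu_z$. Those with more than $\ell^4$ jumps have weight at most $\sum_{j>\ell^4}v_z^j/j!$. This is less than $\mu_z/d$, since $\mu_z\geq(v_z/d)^i/i!$ for some $i\leq\ell^2$. A trajectory which is not self-avoiding arises from one with fewer jumps by inserting a non-trivial closed trajectory into a holding interval. By \eqref{eq:mbasic}, such trajectories with at most $\ell^4$ jumps have weight at most $(\ell^4+1)\mu_ze^k/d$. Hence $\mathcal G$ has weight at least $c\ell^{-4}\mu_z$.

Let $Y(\omega)$ be the number of open trajectories in $\mathcal G$. We claim that
\begin{equation}\label{eq:competitors}
\E Y(\omega+\gamma)\leq C\ell^4\qquad\text{for all }\gamma\in\mathcal G.
\end{equation}
Let $\gamma$ have jump times $t_1,\dots,t_J$. Let $n_i$ be the expected number of trajectories from $\gamma_i$ at time $t_i$ to $z$ at time $v_z$ that are open in $\omega+\gamma$, and put $n_{J+1}=1$. We classify these by the next arrow of $\gamma$ that they use, if any. As $\gamma$ is self-avoiding, \eqref{eq:mbasic} gives $n_i\leq n_{i+1}+(e^k/d)\sum_{j>i}n_j$. Thus $n_i\leq(1+Je^k/d)^J\leq2$. Classifying trajectories from $B$ by the first arrow of $\gamma$ that they use, we get
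\[
\E Y(\omega+\gamma)\leq\mu_z+\sum_{i=1}^Jm_{t_i}(B,\gamma_{i-1})\,n_i\leq1+2eJ,
\]
which proves \eqref{eq:competitors}.

Now let $W(\omega)=\varphi(R_v(B))$. Let $A_\gamma(\omega)$ be the sum over $1\leq i\leq J$ of the number of vertices reached in $\omega$ at time $v$ from $\gamma_i$ at time $t_i$. Then $W(\omega+\gamma)\leq W(\omega)+A_\gamma(\omega)$ and $\E A_\gamma\leq\ell^4e^k$. For $0\leq\lambda\leq\lambda_0:=\ell^{-4}e^{-k}$, we apply \eqref{eq:mecke}, Harris' inequality and Jensen's inequality in turn:
\begin{align*}
\E\bigl[\ind_{z\in R_v(B)}e^{-\lambda W}\bigr]&\geq\E\sum_{\gamma\in\mathcal G\text{ open}}\frac{e^{-\lambda W}}{Y}\geq\int_{\mathcal G}\E\left[\frac{e^{-\lambda W(\omega)}e^{-\lambda A_\gamma(\omega)}}{Y(\omega+\gamma)}\right]d\gamma\\
&\geq\E e^{-\lambda W}\int_{\mathcal G}\frac{e^{-\lambda\E A_\gamma}}{\E Y(\omega+\gamma)}\,d\gamma\geq c\ell^{-8}\mu_z\,\E e^{-\lambda W}.
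\end{align*}
For $z\in B$ the resulting bound is trivial, with $\mu_z=1$. Multiplying by $\varphi(z)$ and summing gives $-\frac{d}{d\lambda}\ln\E e^{-\lambda W}\geq c\ell^{-8}\mu$. By Markov's inequality,
\[
\Pp(W<\ell^{-9}\mu)\leq\exp\bigl(-\lambda_0\mu(c\ell^{-8}-\ell^{-9})\bigr)\leq\exp\bigl(-\ell^{-13}d^{\delta/12}\bigr).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:small}]
We may assume that $v>0$. Each $\abs{R_v(\{y\})}$ is dominated by a rate $1$ Yule process at time $v$, which is geometric with mean $e^v\leq d^{1/10}$. So w.o.p.\ $\abs{R_v(B)}\leq\sqrt d$.

Put $\varphi_r=\min(1,m_r(\cdot,Z))$, and divide $[0,v]$ into at most $1/\delta$ intervals of length at most $k$. By the Markov property, it suffices to show the following. If $\abs{B'}\leq\sqrt d$, $\varphi_r(B')\gtrsim d^\delta$ and $0<u\leq\min(r,k)$, then w.o.p.\ $\varphi_{r-u}(R_u(B'))\gtrsim d^\delta$.

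For any $y$, Lemma \ref{lemma:ballot} i) for the bridge of duration $r$ from $y$ to $Z$ gives
\[
\sum_zm_u(y,z)\varphi_{r-u}(z)=e^{H_0}\,\E e^{-H_u^+}\gtrsim e^{H_0-H_0^+}=\varphi_r(y).
\]
By \eqref{eq:mbasic} we have $m_u(B',z)\leq2$ for all $z$. Hence $\sum_z\varphi_{r-u}(z)\min(1,m_u(B',z))\gtrsim d^\delta$. Vertices at distance more than $\ell^2$ from $B'$ contribute at most $\sqrt d\sum_{j>\ell^2}k^j/j!=o(1)$ to this sum. The claim now follows from Lemma \ref{lemma:density}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:general}]
Write $K=K_s(x)$. We may assume that $B\cap K=\emptyset$. Each vertex of $B$ then contributes less than $d^{-\delta}$ to $M=m_s(B,x)$, so after discarding vertices we may assume that $\ell^{-a}\leq M\leq1$. Consider the bridge of duration $s$ from $B$ to $x$, and put $F_u=\ln m_u(B,X_u)$.

Let $J_u$ be the number of jumps up to time $u$. Since $P^j(B,x)\leq1$, we have $\E e^{J_s}\leq e^{es}/M$. Given $J_s$, the variable $J_k$ is binomial with parameters $J_s$ and $k/s$. Therefore
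\begin{equation}\label{eq:jumps}
\E2^{J_k}=\E(1+k/s)^{J_s}\leq\bigl(\E e^{J_s}\bigr)^{k/s}\leq d.\end{equation}
In particular, w.o.p.\ the bridge stays within distance $\ell^2$ of $B$ up to time $k$. We intersect the events in the three cases below with this event, and restrict all sums and test functions to vertices within that distance.

As $e^{F_k}\geq d^{-J_k}/J_k!$, the bound \eqref{eq:jumps} gives $\|(1-F_k)^+\|_2\leq C\ell^2$. Lemma \ref{lemma:entropy} gives $\E F_k\leq0$, so $\Pp(F_k\leq1)\gtrsim1$ by \eqref{eq:CS}. Conditioning on $X_k$ and applying Lemma \ref{lemma:ballot} i) backwards in time, we obtain
\[
\Pp(F_u\leq2\text{ for all }u\leq k)\gtrsim1.
\]
Let $\sigma$ be the first time $u$ at which $h_u(X_u)\geq e^k/d$. Then at least one of the events
\begin{align*}
E_1&=\{\sigma>k,\ F_k\leq2\},\\
E_2&=\{\sigma\leq k,\ F_\sigma\leq2,\ h_\sigma(X_\sigma)<d^{-\delta}\},\\
E_3&=\{\sigma\leq k,\ h_\sigma(X_\sigma)\geq d^{-\delta}\}
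\end{align*}
has probability $\gtrsim1$. In the first two cases we will show that
\begin{equation}\label{eq:goodmass}
\sum_{z:\,h_k(z)\leq ed^{-\delta/2}}h_k(z)\min(1,m_k(B,z))\gtrsim1.
\end{equation}
Lemma \ref{lemma:density}, with $\varphi=d^{\delta/2}h_k/e$ on the range of this sum and $\varphi=0$ elsewhere, then gives $h_k(R_k(B))\gtrsim1$ w.o.p. This is the first alternative of the proposition.

\emph{Case 1: $\Pp(E_1)\gtrsim1$.} On $E_1$ we have $h_k(X_k)<e^k/d$ and $m_k(B,X_k)\leq e^2$. So \eqref{eq:goodmass} follows from \eqref{eq:bridge}.

\emph{Case 2: $\Pp(E_2)\gtrsim1$.} Lemma \ref{lemma:ballot} ii), applied from time $\sigma$, shows that
\begin{equation}\label{eq:case2}
\Pp\bigl(E_2,\ h_k(X_k)\leq ed^{-\delta/2}\bigr)\gtrsim1.
\end{equation}
For a vertex $z$, let $u_z$ be the largest $u\leq k$ with $m_u(B,z)\leq e^2$. If $E_2$ occurs and $X_\sigma=z$, then $\sigma\leq u_z$. Using \eqref{eq:mbasic}, the bound $h_\sigma(X_\sigma)\geq e^k/d$ and \eqref{eq:hold}, we find
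\[
M\,\Pp(E_2,\ X_k=z)=h_k(z)\,M\,\E\left[\ind_{E_2}\frac{m_{k-\sigma}(X_\sigma,z)}{h_\sigma(X_\sigma)}\right]\leq h_k(z)\bigl(M+m_{u_z}(B,z)\bigr)\leq9h_k(z).
\]
By \eqref{eq:bridge}, the left-hand side is also at most $h_k(z)m_k(B,z)$. Hence \eqref{eq:case2} implies \eqref{eq:goodmass}.

\emph{Case 3: $\Pp(E_3)\gtrsim1$.} On $E_3$ we have $X_\sigma\in K$, and so $\sigma>0$. Since $h_u(z)$ decreases in $u$, the bridge jumps at time $\sigma$. Let $Q$ be the set of vertices with a neighbor in $K$, and let $\sigma'$ be the first time $u$ at which $X_u\in Q$ and $h_u(X_u)\leq e^k/d$. On $E_3$ these conditions hold just before time $\sigma$. By \eqref{eq:hold},
\[
m_k(B,Q)\geq M\,de^{-k}\sum_{y\in Q}\Pp(\sigma'\leq k,\ X_{\sigma'}=y)\gtrsim de^{-k}.
\]
As $m_k(B,y)\leq e^k$ for all $y$, it follows that $\sum_{y\in Q}\min(1,m_k(B,y))\gtrsim de^{-2k}=d^{1-\delta/2}$. Lemma \ref{lemma:density} with $\varphi=\ind_Q$ shows that w.o.p.\ $\abs{R_k(B)\cap Q}\geq d^{1-\delta}$. Thus $R_k(B)$ is close to $K$.
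\end{proof}

\section{Proof of Proposition \ref{prop:move}}\label{sec:move}

We begin with the lemma that produces the rate $\theta$. Given $\varphi:\Gamma\to[0,1]$, call a vertex $z$ \emph{heavy} if $\E_\xi\,\varphi(z\xi)\geq d^{-10\delta}$. Since $10\delta\ell$ is much smaller than $L$, this condition places almost no constraint on any single step of $\xi$.

\begin{lemma}\label{lemma:heavy}
Suppose that $B$ contains a heavy vertex, or that at least $\frac12d^{1-\delta}$ vertices of $B$ have a heavy neighbor. Then the property of containing at least $d^\delta$ vertices $y$ with $\sum_zm_L(y,z)\varphi(z)\geq d^\delta$ is reached from $B$ in time $L$.
\end{lemma}

\begin{proof}
For integers $0\leq j\leq5\delta\ell$, let
\[
\mathcal H_j=\{z:P^{L-j}\varphi(z)\geq2^{-j}d^{-10\delta}\},
\]
so that $\mathcal H_0$ is the set of heavy vertices. Every $y\in\mathcal H_j$ satisfies
\[
\sum_zm_L(y,z)\varphi(z)\geq\frac{L^{L-j}}{(L-j)!}P^{L-j}\varphi(y)\geq2^{L-2j-1}d^{-10\delta}\geq d^\delta.
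\]
It therefore suffices to infect $d^\delta$ vertices of some $\mathcal H_j$.

Let $j\leq4\delta\ell$ and $z\in\mathcal H_j$. We claim that
\begin{equation}\label{eq:mostg}
zg\in\mathcal H_{j+1}\quad\text{for at least }(1-\eps/4)d\text{ elements }g\in S.
\end{equation}
Put $n=L-j$, and choose $(g_1,\dots,g_n)\in S^n$ with probability proportional to $\varphi(zg_1\cdots g_n)$. The relative entropy of this law with respect to the uniform law is at most $-\ln P^n\varphi(z)\leq13\delta\ell$. By \eqref{eq:swap}, every $g_i$ has the same law as $g_1$, namely
\[
\nu(g)=\frac{P^{n-1}\varphi(zg)}{d\,P^n\varphi(z)}.
\]
Relative entropy with respect to a product measure is superadditive, so that of $\nu$ is at most $13\delta\ell/n\leq26\sqrt\delta$. By Pinsker's inequality, the fraction of $g\in S$ with $\nu(g)<1/(2d)$ is at most $8\delta^{1/4}\leq\eps/4$. This proves \eqref{eq:mostg}.

We grow the infection in rounds. Suppose that $Y$ is a set of infected vertices, each with at least $(1-\eps/4)d$ designated outgoing edges. Let $Y'$ be the set of vertices that receive an arrow along a designated edge during the next $b$ units of time. Vertices belong to $Y'$ independently, and each is the head of at most $\abs Y$ designated edges. By concavity of $r\mapsto1-e^{-br/d}$,
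\begin{equation}\label{eq:round}
\E\abs{Y'}\geq(1-\eps/4)\,d\,\bigl(1-e^{-b\abs Y/d}\bigr).
\end{equation}
By Chernoff's bound there is thus a constant $b_0$, depending only on $\eps$, such that a round of length $b_0$ with $\abs Y\geq\frac12\ell^{5/4}$ w.o.p.\ gives $\abs{Y'}\geq\min(2\abs Y,(1-\eps)d)$.

Suppose first that $B$ contains no heavy vertex. If $y$ has a neighbor $z\in\mathcal H_j$, we designate the edges from $y$ to $yg$ for $g$ as in \eqref{eq:mostg}. Right multiplication is an automorphism, so $yg$ has the neighbor $zg\in\mathcal H_{j+1}$. After $j\leq1.5\delta\ell$ rounds of length $b_0$, w.o.p.\ at least $(1-\eps)d$ infected vertices have a neighbor in $\mathcal H_j$. A vertex of $\mathcal H_j$ is then infected within an exponential waiting time of rate at least $1-\eps$.

In either case we now have an infected vertex $z\in\mathcal H_j$ with $j\leq1.5\delta\ell$. From here on we designate the edges leading from $\mathcal H_i$ to $\mathcal H_{i+1}$, for successive $i$. We wait until $z$ has sent arrows to $\lceil\sqrt\ell\rceil$ distinct vertices of $\mathcal H_{j+1}$. This takes $\lceil\sqrt\ell\rceil$ further exponential waiting times of rate at least $1-\eps$. By \eqref{eq:round}, one round of length $\ell^{3/4}$ then w.o.p.\ gives at least $\frac12\ell^{5/4}$ infected vertices of $\mathcal H_{j+2}$. At most $1.5\delta\ell$ more rounds of length $b_0$ w.o.p.\ give $d^\delta$ infected vertices of some $\mathcal H_i$ with $i\leq4\delta\ell$.

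The rounds have total length at most $3b_0\delta\ell+\ell^{3/4}\leq L$. The sum $\Delta$ of the waiting times satisfies $\E e^{\theta\Delta}\leq\eps^{-\sqrt\ell-2}=d^{o(1)}$. Markov's inequality gives \eqref{eq:reached}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:move}]
When $v=t$, we will prove the stronger statement that the property of containing $x$ is reached in time $t+5L$. This also covers $v>t$, so assume that $v\leq t$, and put $t'=t-v$. Call a set $R$ \emph{advanced} if
\begin{equation}\label{eq:advanced}
m_{t'}(R,x)\geq1\qquad\text{or}\qquad\E_\xi\,m_{t'+2k}(R,x\xi)\geq d^{-6\delta}.
\end{equation}
By \eqref{eq:pad}, every advanced set satisfies $\Theta(R,x)\leq t'+2L$. We first show that an advanced set is reached from $B$ in time $v+k+2L$.

Let $I=\max(0,\lfloor v/k\rfloor-1)$, so that $I+1\leq1/(5\delta)$ and $t-Ik\leq t'+2k$. For each value of $\xi$ with $m_t(B,x\xi)\geq1$, apply Proposition \ref{prop:general} up to $I$ times with the target $x\xi$. We find that w.o.p.\ one of the following $I+1$ alternatives holds: either $m_{t-Ik}(R_{Ik}(B),x\xi)\gtrsim1$, or $R_{(i+1)k}(B)$ is close to $K_{t-ik}(x\xi)$ for some $0\leq i<I$. By Markov's inequality, w.o.p.\ the values of $\xi$ for which this fails have total probability at most $\frac14$. One of the alternatives then holds for a set of values of probability at least $\delta$. If it is the first alternative, then $R_{Ik}(B)$ is advanced.

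For the other alternatives we use the Markov property at time $(i+1)k$. Put $s=t-ik$ and $K=K_s(x)$, and note that $K_s(x\xi)=K\xi$. It suffices to prove the following claim: \emph{if $B'$ is close to $K\xi$ for all $\xi$ in a set $\Xi$ of probability at least $\delta$, then an advanced set is reached from $B'$ in time $s-t'+2L$.}

Let $\mathcal H$ be the set of heavy vertices for $\varphi=\ind_K$. As $\xi^{-1}$ has the same law as $\xi$,
\[
\mathcal H=\{z:\Pp_\xi(z\in K\xi)\geq d^{-10\delta}\}.
\]
If $B'$ satisfies the hypothesis of Lemma \ref{lemma:heavy}, then in time $L$ we reach $\lceil d^\delta\rceil$ vertices $y$ with
\[
m_{s+L}(y,x)\geq d^{-\delta}m_L(y,K)\geq1.
\]
Apply Proposition \ref{prop:small} to these vertices, with $Z=\{x\}$, for the time $s+L-t'\leq\ell/10$. This gives the first condition in \eqref{eq:advanced}.

Suppose instead that $B'$ does not satisfy that hypothesis. Then different values of $\xi$ rely on different vertices, and we exploit this by aiming for many targets at once. Let $\rho(z)=1$ for $z\in B'$, and otherwise let $\rho(z)$ be the probability that $z$ receives an arrow from $B'$ within one unit of time. Thus $\rho(z)$ is at least $1/(2d)$ times the number of neighbors of $z$ in $B'$. For $\xi\in\Xi$, either $B'$ meets $K\xi\setminus\mathcal H$, or at least $\frac12d^{1-\delta}$ vertices of $B'$ have a neighbor in this set. Hence
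\begin{equation}\label{eq:light}
\rho(K\xi\setminus\mathcal H)\geq\tfrac14d^{-\delta}\qquad\text{for all }\xi\in\Xi.
\end{equation}
Let $\xi_1,\dots,\xi_n$ be independent copies of $\xi$, where $n=\lceil d^{5\delta}\rceil$, and put $A_j=\bigcup_{r\leq j}K\xi_r\setminus\mathcal H$. As long as $\rho(A_j)\leq d^{3\delta}$, the definition of $\mathcal H$ gives $\E_\xi\,\rho(K\xi\cap A_j)\leq d^{-7\delta}$. By \eqref{eq:light} and Markov's inequality, we then have $\rho(A_{j+1})\geq\rho(A_j)+\frac18d^{-\delta}$ with conditional probability at least $\delta/2$. So w.o.p.\ $\rho(A_n)\geq d^{3\delta}$. By Chernoff's bound, w.o.p.\ $R_1(B')$ contains $\lceil d^{2\delta}\rceil$ vertices of $A_n$.

Each of these vertices $z$ has $m_s(z,Z)\geq d^{-\delta}$, where $Z=\{x\xi_1,\dots,x\xi_n\}$. By Proposition \ref{prop:small}, the set $R=R_{1+s-t'}(B')$ w.o.p.\ satisfies $m_{t'}(R,Z)\geq1$. But $R$ is independent of $Z$, so Markov's inequality, applied conditionally on $R$, gives
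\[
\Pp\Bigl(\E_\xi\,m_{t'}(R,x\xi)<\frac1{2n}\Bigr)\leq2\,\Pp\bigl(m_{t'}(R,Z)<1\bigr).
\]
Thus w.o.p.\ $R$ satisfies the second condition in \eqref{eq:advanced}. This proves the claim, and with it the proposition for $v<t$.

Finally, let $t'=0$ and let $R$ be an advanced set. The first condition in \eqref{eq:advanced} says that $x\in R$. The second implies that $x$ is heavy for the function $\varphi=e^{-2k}m_{2k}(\cdot,R)$, which takes values in $[0,1]$. In that case we start an infection from $\{x\}$. By Lemma \ref{lemma:heavy}, in time $L$ it reaches $\lceil d^\delta\rceil$ vertices $y$ with $m_{L+2k}(y,R)\geq1$. By Proposition \ref{prop:small} with $Z=R$, it w.o.p.\ meets $R$ after a further time $L+2k$. By \eqref{eq:dual}, the property of containing $x$ is therefore reached from $R$ in time $2L+2k$. The total time is $t+4L+3k\leq t+5L$, as required.
\end{proof}

\section{Proof of Theorem \ref{thm:healthy}}\label{sec:healthy}

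For \eqref{eq:healthylower}, let $x\neq o$ and $s=\min(t,\tau(x))$. The power series $m_s(o,x)$ has no constant term, so $m_{(1-\eps)s}(o,x)\leq1-\eps$. Hence $x$ is healthy at time $(1-\eps)s$ with probability at least $\eps$. Independently, no arrow points to $x$ between this time and $(1-\eps)t$ with probability at least $e^{-(t-s)}$. Summing over $x$ gives the bound.

For \eqref{eq:healthyupper}, it suffices to treat small $\eps$ and to obtain the factor $e^{3\eps t}$ in place of $e^{\eps t}$. Let $\psi(r)=\min(1,e^{\theta r})$, with $\psi(-\infty)=0$, and define
\[
\Phi_a(B)=\sum_{x\in\Gamma}\psi\bigl(\Theta(B,x)-a\bigr).
\]
Note that $\Phi_0(B)=\abs{\Gamma\setminus B}$. We claim that, for every non-empty $B$, every $a\in\mathbb R$ and $0\leq w\leq\ell/20$,
\begin{equation}\label{eq:recursion}
\E\,\Phi_{a-w+2L}\bigl(R_{w+5L}(B)\bigr)\leq d^{o(1)}\,\Phi_a(B).
\end{equation}

For $x\notin B$, let $t_x$ be the least $s\geq0$ with $\Pp_\xi(m_s(B,x\xi)\geq1)\geq\frac12$, and put
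\[
\Delta_x=\Bigl(\Theta\bigl(R_{w+5L}(B),x\bigr)-(t_x-w+2L)\Bigr)^+.
\]
By \eqref{eq:pad} we have $\Theta(B,x)\leq t_x+L$, so $\Delta_x\leq w$. For $0\leq r\leq w$, Proposition \ref{prop:move} with $v=w-r$ gives $\Pp(\Delta_x>r)\leq d^{o(1)}e^{-\theta r}$. Hence $\E e^{\theta\Delta_x}\leq d^{o(1)}$. Since $\psi$ is increasing and $\psi(r+\Delta_x)\leq e^{\theta\Delta_x}\psi(r)$, the left-hand side of \eqref{eq:recursion} is at most
\[
d^{o(1)}\sum_{x\notin B}\psi(t_x-a).
\]
If $t_x=0$, then $t_x\leq\Theta(B,x)$. If $t_x>0$, then $\Pp_\xi(\Theta(B,x\xi)\geq t_x)\geq\frac12$. In both cases,
\[
\psi(t_x-a)\leq\psi\bigl(\Theta(B,x)-a\bigr)+2\,\E_\xi\,\psi\bigl(\Theta(B,x\xi)-a\bigr).
\]
As $x\mapsto x\xi$ permutes $\Gamma$, the right-hand side sums over $x\notin B$ to at most $3\Phi_a(B)$. This proves \eqref{eq:recursion}.

Given $t\geq\ell$, let $j=\lceil25t/\ell\rceil$ and $w=t/j+2L$. Then $\ell/26\leq t/j\leq\ell/25$. For $\delta$ small enough we thus have $w\leq\ell/20$ and $j(w+5L)\leq(1+\eps)t$. Applying \eqref{eq:recursion} $j$ times, starting from $a=t$ and $B=\{o\}$, we conclude that
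\[
\E\abs{\Gamma\setminus R_{(1+\eps)t}(\{o\})}\leq e^{o(t)}\sum_{x\neq o}e^{-\theta(t-\tau(x))^+}\leq e^{3\eps t}\,U(t).
\]
\qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Recall that passage times have been multiplied by $d$. By \eqref{eq:Lambdalower} we have $\Lambda\geq\ln N\geq\ell$. Since $U(t)\leq e^{\Lambda-t}$, Theorem \ref{thm:healthy} and transitivity give, for all $t\geq\ell$,
\[
\Pp\bigl(C_G>(1+\eps)t\bigr)\leq e^{\Lambda-(1-\eps)t},\qquad\Pp\bigl(D_G>(1+\eps)t\bigr)\leq e^{\Lambda+\ln N-(1-\eps)t}.
\]
This proves both upper bounds. It also shows that the two ratios in the theorem have bounded moments of all orders, so only the lower bounds in probability remain.

Let $A_t=\{x\neq o:\tau(x)\geq t\}$. As $0<\tau\leq\Lambda$, we have $e^\Lambda\leq\sum_{t=0}^{\lfloor\Lambda\rfloor}e^{t+1}\abs{A_t}$. We can therefore choose $t$ with
\[
t+\ln\abs{A_t}\geq(1-o(1))\Lambda.
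\]
If $n$ vertices are healthy at some time, then the remaining time until $G$ is covered dominates the maximum of $n$ independent mean $1$ exponential variables, because each of them must receive an arrow. This maximum is $\ln n+O_{\Pp}(1)$.

Suppose first that $t\leq(1+\eps)\ln N$, so that $\Lambda\leq(2+\eps+o(1))\ln N$. At time $(1-\eps)\ln N$ the expected number of infected vertices is at most $N^{1-\eps}$. Hence $C_G\geq(2-2\eps)\ln N\geq(1-2\eps)\Lambda$ with probability $1-o(1)$.

Suppose next that $t>(1+\eps)\ln N$. We have $m_r(x,x)\geq e^r/N$ for all $r$, by the spectral theorem. So for $x\in A_t$,
\[
m_{\eps t/4}(o,x)\leq\frac{m_t(o,x)}{m_{(1-\eps/4)t}(x,x)}\leq N^{-\eps/2}.
\]
A power series with non-negative coefficients is log-convex in the logarithm of its argument. Interpolating with $m_t(o,x)\leq1$, we get $m_{(1-\eps)t}(o,x)\leq N^{-c}$ for some $c=c(\eps)>0$. Thus, with probability $1-o(1)$, at least half of $A_t$ is healthy at time $(1-\eps)t$. It follows again that $C_G\geq(1-2\eps)\Lambda$ with probability $1-o(1)$.

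For the diameter, let $s=(1-\eps)\ln N$, and let $\mathcal X$ be the set of vertices all of whose edges have passage time at least $s$. Then $\E\abs{\mathcal X}=N^\eps$. The events $x\in\mathcal X$ and $y\in\mathcal X$, for $x\neq y$, are independent unless $x$ and $y$ are adjacent, in which case their covariance is $e^{-2s}(e^{s/d}-1)$. Hence
\[
\frac{\operatorname{Var}\abs{\mathcal X}}{(\E\abs{\mathcal X})^2}\leq N^{-\eps}+\frac{se^{s/d}}{N}=o(1).
\]
A self-avoiding path from $x$ to another vertex uses exactly one edge at $x$. By the memoryless property, the law of $\max_yT(x,y)$ given $x\in\mathcal X$ is therefore that of $s+C_G$. So the expected number of $x\in\mathcal X$ with $\max_yT(x,y)<s+(1-2\eps)\Lambda$ is $o(N^\eps)$. With probability $1-o(1)$ some vertex of $\mathcal X$ is not of this kind, and then $D_G\geq(1-2\eps)(\Lambda+\ln N)$.
\qed

\begin{proof}[Proof of Corollary \ref{cor:23}]
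If the spectral gap is $\lambda$, then $p_t(o,x)\geq1/N-e^{-\lambda t}$. If $p_s(o,\cdot)$ is within $\frac14$ of uniform in total variation, then
\[
p_{2s}(o,x)\geq\frac1N\Bigl(\sum_z\min\bigl(p_s(o,z),p_s(x,z)\bigr)\Bigr)^2\geq\frac1{4N}.
\]
Since $\min_xp_t(o,x)$ is non-decreasing in $t$, either hypothesis gives $\max_x\tau(x)\leq(1+o(1))\ln N$. Together with \eqref{eq:Lambdalower}, this shows that $\Lambda\sim2\ln N$.
\end{proof}

\begin{remark}\label{rem:counter}
Normality cannot be dropped. Let $\Gamma=\mathbb Z_q^2\rtimes\mathbb Z_2$, where the involution swaps the two coordinates, and let $S$ consist of the involution and the elements $(a,0)$ with $a\neq0$. The Cayley graph has degree $q$ and consists of $2q$ cliques of order $q$ joined by a perfect matching.

Random walks that use the matching once or twice show that $p_t(o,x)\geq cq^{-4}$ for all $x$ and $1\leq t\leq q$. Hence $\Lambda\leq6\ln q+O(1)$.

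On the other hand, consider an infection entering a clique. At time $s$ later, its descendants within that clique send arrows along the matching at expected rate at most $\min(1,e^s/q)$. For each fixed $0<\alpha<1$ we have $\int_0^\infty e^{-\alpha s}\min(1,e^s/q)\,ds\leq\frac12$ when $q$ is large. Summing over chains of such arrows, the expected number of cliques reached by time $t$ is at most $2e^{\alpha t}$. As $\alpha$ is arbitrary, $C_G/\Lambda\to\infty$ in probability.
\end{remark}

\end{document}
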